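# Optimal Coupling of Random Walks and Brownian Motion under Convex Loss: Exact Wasserstein Constants in Donsker's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how closely a random walk in $\mathbb R^d$ can be coupled with Brownian motion when the error is measured by a convex loss averaged over time. With the error normalized by $\sqrt{\log n}$, the minimal loss over $n$ steps converges to the value of a martingale control problem determined by the third moments of the steps. This gives the exact first-order asymptotics of the $p$-Wasserstein distance on $L^p[0,1]$ in Donsker's theorem for skewed steps, for every $1\le p<\infty$, every dimension and every norm. On the line the optimal error is Gaussian and all constants are explicit. In the plane, an example shows that adapting the coupling across scales can give a strict improvement. Only finitely many moments are assumed, and lattice laws are allowed.

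## 1 Introduction

Brownian approximations of partial sums underlie much of sequential analysis, queueing theory and inference for nonstationary time series. Their accuracy is usually described by a coupling. Komlós, Major and Tusnády (1975, 1976) showed that a walk with an exponential moment can be kept within $O(\log n)$ of a Brownian motion for $n$ steps. Einmahl (1989) and Zaitsev (1998) gave multivariate versions. By a theorem of Bártfai (1966), this order cannot be improved for the maximal error unless the steps are Gaussian.

That obstruction comes from a few exceptional stretches of the path, so it does not apply to errors averaged over time. Averaged errors define the Wasserstein distance $\mathcal W_p$ on $L^p[0,1]$, for which the couplings above give the bound $O(n^{-1/2}\log n)$. Under polynomial moments, slower rates in stronger norms are given by, e.g., Coutin and Decreusefond (2020) and Fang et al. (2026). The theory for a single partial sum is much more precise. It includes exact constants (Rio, 2011), expansions and multivariate refinements (Bobkov, 2018; Bonis, 2024), and general convex costs (Dedecker et al., 2026). To our knowledge, the published literature identifies neither the order nor the constant for the whole path.

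We find both whenever the third moments do not all vanish. For example, for real steps with unit variance and third moment $\kappa\ne0$,
$$
\mathcal W_1\sim\frac{|\kappa|}{\pi\sqrt{6\sqrt3}}\sqrt{\frac{\log n}{n}}.
$$
The reason is that skewness forces a displacement of order one at every scale, and these displacements accumulate as a martingale. For vector steps there is some freedom in the direction of each displacement. For a nonquadratic loss the best direction depends on the error already accumulated, which leads to a control problem.

The closest earlier work concerns planar random matching, where a logarithm also arises from a sum over scales (Ajtai et al., 1984). Ambrosio et al. (2019) obtained the quadratic constant by linearization. Armegioiu et al. (2026) treated all powers through a martingale control problem in logarithmic scale and its convex dual, and our limit has the same form. Here, however, the transported measures live on path space, the imbalance between them is a cubic Edgeworth term, and the limit is a different control problem.

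Our upper bound refines the dyadic method of Komlós, Major and Tusnády by polynomial corrections of Gaussian vectors (cf. Davie, 2014). It also conditions on unordered groups of steps, a device whose two-element version is the random halving used by Fang et al. (2026). Our lower bound rests on an approximate moment identity that every efficient coupling must satisfy. Its weights may be arbitrary bounded functions of noisy observations at sufficiently lagged scales. This freedom permits a stopping argument that reaches $p=1$.

Section 2 fixes notation, and Section 3 states the assumptions and the limiting problem. Section 4 gives the main results, Section 5 gives examples, and Section 6 concludes. The proofs are in the Appendix.

## 2 Preliminaries

### 2.1 Notation

We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and inner product of vectors, matrices and tensors, and $\|\cdot\|_r$ for the $L^r$ norm. The notation $A\succ0$ means that $A$ is symmetric and positive definite.

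In any dimension, $\gamma$ is the standard Gaussian measure, $\varphi$ is its density, and $G$ is a vector with law $\gamma$. The Hermite tensors are $\mathrm{He}_k=(-1)^k\varphi^{-1}D^k\varphi$, and the *$k$th chaos* is the span of the entries of $\mathrm{He}_k$. For a vector field $v$ we put $\partial^*v(z)=\langle z,v(z)\rangle-\operatorname{div}v(z)$.

### 2.2 Coupling costs

Let $X,X_1,X_2,\dots$ be iid in $\mathbb R^d$. Let $S(t)$ be the linear interpolation of their partial sums, and let $B$ be a standard Brownian motion. Given a coupling, write $\delta=S-B$. For a loss $g$, define
$$
\mathcal T_n(g)=\inf\ \frac1n\int_0^n\mathbb E\,g\Big(\frac{\delta(t)}{\sqrt{\log n}}\Big)\,dt,
$$
where the infimum is over all couplings.

Fix a norm $\|\cdot\|$ on $\mathbb R^d$. Let $\mathcal W_p(n)$ be the $p$-Wasserstein distance on $L^p([0,1];\|\cdot\|)$ between the laws of $n^{-1/2}S(n\,\cdot)$ and $B$. By scaling,
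$$
\mathcal W_p(n)^p=(\log n/n)^{p/2}\,\mathcal T_n(\|\cdot\|^p).
$$

## 3 Setting and limiting problem

**Assumption 1.** For some $p\in[1,\infty)$ and $q=\max(p,2)$, the following hold.

(a) The function $g:\mathbb R^d\to\mathbb R$ is convex, and $c|x|^p-C\le g(x)\le C(1+|x|^p)$ for some $c,C>0$.

(b) $\mathbb EX=0$, $\mathbb EXX^\top=I$ and $\mathbb E|X|^{2q}<\infty$.

Part (a) covers powers of norms, as well as the Huber and check losses. It implies
$$
|g(x+y)-g(x)|\le C|y|(1+|x|+|y|)^{p-1}.\tag{1}
$$
The normalization in (b) loses nothing, since a nonsingular covariance $\Sigma$ is handled by the loss $g(\Sigma^{1/2}\cdot)$. For $p\le2$, four moments suffice.

Let $K=\mathbb EX^{\otimes3}$. For a positive semidefinite matrix $A$ with eigenvalues $\alpha_i$ and orthonormal eigenvectors $e_i$, put
$$
H(A)=\sum_{i,j,k=1}^dK(e_i,e_j,e_k)^2\,\chi(\alpha_i,\alpha_j,\alpha_k),\qquad
\chi(\alpha_1,\alpha_2,\alpha_3)=\frac1{12\pi}\sqrt{\frac{\alpha_1\alpha_2\alpha_3}{\alpha_1+\alpha_2+\alpha_3}},
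$$
with $\chi(0,0,0)=0$. By functional calculus, $H$ is continuous and does not depend on the choice of eigenvectors. Define
$$
\mathcal C=\{\Gamma=\Gamma^\top:\ \operatorname{tr}(A\Gamma)\ge H(A)\text{ for all }A\succ0\}.
$$

A continuous martingale $(M_s)_{0\le s\le1}$, on any filtered probability space, is called *admissible* if $M_0=0$ and $d\langle M\rangle_s=\Gamma_s\,ds$ for a bounded $\mathcal C$-valued process $\Gamma$. The limiting problem is
$$
V(g)=\inf\{\mathbb Eg(M_1):M\text{ admissible}\}.
$$
Its value is finite, because $\mathcal C$ contains large multiples of $I$.

## 4 Main results

### 4.1 The general limit

**Theorem 4.1.** *Under Assumption 1, $\mathcal T_n(g)\to V(g)$. In particular, for every norm,*
$$
\sqrt{n/\log n}\ \mathcal W_p(n)\longrightarrow V(\|\cdot\|^p)^{1/p}.
$$
*The last limit is positive if and only if $K\ne0$.*

**Remark 4.1.** The function $H$ is homogeneous and, by Lemma B.2, concave. A supergradient $\Gamma$ of $H$ at $A\succ0$ therefore belongs to $\mathcal C$ and satisfies $\operatorname{tr}(A\Gamma)=H(A)$. Hence $V(g)=H(A)$ for $g(x)=x^\top Ax$. For general $g$, the formal Bellman equation is $\partial_su=\frac12H(D^2u)$. We do not use this equation.

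### 4.2 Real-valued steps

For $d=1$, let $\kappa=\mathbb EX^3$ and $c_*=\kappa^2/(12\sqrt3\,\pi)$. Then $\mathcal C=[c_*,\infty)$, and the control problem has an explicit solution.

**Corollary 4.1.** *Let $d=1$ and let Assumption 1 hold.*

*(i) We have $\mathcal T_n(g)\to\mathbb Eg(\sqrt{c_*}\,G)$.*

*(ii) Suppose that $p>1$ and $g$ is strictly convex, and consider any couplings whose costs converge to this limit. If $t$ is uniform on $[0,n]$ and independent of the paths, then $\delta(t)/\sqrt{\log n}$ converges in law to $N(0,c_*)$.*

**Remark 4.2.** Thus one Gaussian law gives the optimal value for all these losses. By (ii), it is the error law of every asymptotically optimal coupling for a strictly convex loss with $p>1$.

## 5 Examples

### 5.1 Poisson and exponential steps

Centered Poisson steps with unit variance have $\kappa=1$, so
$$
\mathcal W_p(n)\sim\|G\|_p\sqrt{\frac{\log n}{12\sqrt3\,\pi n}},\qquad 1\le p<\infty.
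$$
The lattice structure does not affect this constant. For centered unit exponential steps, $\kappa=2$ and the constant doubles.

### 5.2 A planar walk

In higher dimensions one might expect that it is enough to optimize over constant covariances. This fails even for a very simple walk.

**Proposition 5.1.** *Let $X/\sqrt2$ be uniform on the cube roots of unity in $\mathbb R^2$. Then*
$$
\lim_{n\to\infty}\mathcal T_n(|\cdot|)<\min_{\Gamma\in\mathcal C}\mathbb E|\Gamma^{1/2}G|.
$$

## 6 Concluding Remarks

To first order, the optimal time-averaged error in Donsker's theorem depends only on the covariance and the third moments of the steps. It is Gaussian on the line and is described by a controlled martingale in general. We do not claim that the moment condition is optimal, and when $K=0$ the theorem gives only $\mathcal W_p(n)=o(\sqrt{\log n/n})$.

# Appendix

Appendix A collects standard inequalities, Appendix B states four auxiliary results, and Appendix C contains the proofs.

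Throughout, $b\ge4$ is an integer. A *level-$j$ block* is an interval $[ib^j,(i+1)b^j)$. We write $u_j=u_j(t)$ for the fractional part of $t/b^j$, and set
$$
L=\lfloor\log_b(n/\log n)\rfloor.
$$
We always let $n\to\infty$ with $b$ fixed. Constants may depend on $b$ unless stated otherwise.

## A Mathematical preliminaries

The inequality of Fuk and Nagaev (1971), combined with Etemadi's maximal inequality, gives
$$
\mathbb P\Big(\max_{t\le N}|S(t)|>x\Big)\le CNx^{-4}+Ce^{-cx^2/N}.\tag{A.1}
$$
The same bound holds for $B$.

Let $W_q$ be the Wasserstein distance on a Euclidean space of fixed dimension. We use two known bounds:
$$
W_q(\mu,\nu)^q\le2^{q-1}\int|z|^q\,d|\mu-\nu|,\qquad
W_q(\nu,\gamma)\le C\|d\nu/d\gamma-1\|_{L^q(\gamma)}.\tag{A.2}
$$
The first is Theorem 6.15 of Villani (2009). For the second, Proposition 3 of Ledoux and Zhu (2019) gives
$$
W_q(\nu,\gamma)\le q\|\nabla(-\mathcal L)^{-1}(d\nu/d\gamma-1)\|_{L^q(\gamma)},
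$$
where $\mathcal L$ is the Ornstein–Uhlenbeck generator. One then integrates the Mehler bound $\|\nabla e^{s\mathcal L}\|_{q\to q}\le C(e^{2s}-1)^{-1/2}$.

**Lemma A.1.** *Let $\mu$ have probability density $\varphi(1+f)+\Delta$, where $\|f\|_{L^q(\gamma)}\le1$ and $\theta=\int(1+|z|^q)|\Delta|\le1/2$. Then*
$$
W_q(\mu,\gamma)\le C(\|f\|_{L^q(\gamma)}+\theta^{1/q}).
$$

*Proof.* The density of $\mu$ is nonnegative, so it differs from $\varphi(1+f)^+$ by at most $|\Delta|$. Normalize the latter function to a probability $\nu$. The normalizing constant is within $\theta$ of one. Now apply the first bound in (A.2) to $(\mu,\nu)$ and the second to $(\nu,\gamma)$. ∎

## B Supplementary theoretical results

### B.1 Affine control problems

Let $\mathcal H$ be a finite-dimensional Hilbert space. Using an orthonormal basis, identify $\mathcal H^d$ with the $d\times\dim\mathcal H$ matrices. Let $W$ be a standard Brownian motion in $\mathcal H$. For a nonempty affine subspace $\mathcal A\subset\mathcal H^d$, put
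$$
h_{\mathcal A}(A)=\min_{\sigma\in\mathcal A}\operatorname{tr}(A\sigma\sigma^\top),\qquad
V_{\mathcal A}(g)=\inf_\sigma\mathbb Eg\Big(\int_0^1\sigma_s\,dW_s\Big).
$$
The infimum is over bounded $\mathcal A$-valued processes that are progressive in the filtration of $W$. We write $g^*$ for the convex conjugate of $g$.

**Lemma B.1.** *(i) Let $M$ be a continuous martingale with $M_0=0$ and bounded covariance rate $\Gamma_s$. If $\operatorname{tr}(A\Gamma_s)\ge h_{\mathcal A}(A)$ for all $A\succ0$, then $V_{\mathcal A}(g)\le\mathbb Eg(M_1)$.*

*(ii) Suppose that $\mathcal A=\{\sigma:\langle\sigma,\rho\rangle=a(\rho)\text{ for all }\rho\in\mathcal R\}$, where $a$ is linear on a subspace $\mathcal R$. For every $\varepsilon>0$ there is a bounded martingale $Y=y_0+\int\rho\,dW$, with $\rho_s\in\mathcal R$, such that*
$$
\mathbb E\int_0^1a(\rho_s)\,ds-\mathbb Eg^*(Y_1)\ge V_{\mathcal A}(g)-\varepsilon.
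$$

### B.2 Two models for one block

*Upper model.* For $1\le r<b$ and $1\le i\le b$, let
$$
c_r(i)=\sqrt{2/b}\,\cos\big(\pi r(i-\tfrac12)/b\big).
$$
These vectors form an orthonormal basis of the orthogonal complement of the constants in $\mathbb R^b$. Let $P_r$ be the polygon on $[0,1]$ with $P_r(i/b)=\sum_{i'\le i}c_r(i')$. Put
$$
\tau^+_{jkl}=\sum_ic_j(i)c_k(i)c_l(i),\qquad T^+=\tau^+\otimes K.
$$
A *corrector* is a vector field $v=(v_r)$ on $(\mathbb R^d)^{b-1}$ whose components lie in the second chaos and which satisfies $\partial^*v=\frac16\langle T^+,\mathrm{He}_3\rangle$. Define
$$
\sigma_v(z,u)=\sum_rP_r(u)v_r(z),\qquad
\mathcal A^+=\{\sigma_v/\sqrt{\log b}:\ v\text{ a corrector}\}.
$$
The underlying space $\mathcal H^+\subset L^2(\gamma\otimes du)$ is spanned by the products of the $P_r$ with the second chaos.

*Lower model.* Let $\Psi$ be the space of polygons on $[0,1]$, with nodes $i/b$, that vanish at both ends and are orthogonal in $L^2$ to the affine functions. Choose an $L^2$-orthonormal basis $(\psi_r)$ of $\Psi$ whose derivatives are also orthogonal. Put
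$$
\tau^-_{jkl}=\int_0^1\psi_j\psi_k\psi_l,\qquad T^-=\tau^-\otimes K.
$$
For a smooth function $\Phi$ on $(\mathbb R^d)^{b-3}$, define
$$
\rho_\Phi(z,u)=-\sum_r\psi_r'(u)\nabla_r\Phi(z),\qquad
\ell(\Phi)=\tfrac16\langle T^-,\mathbb ED^3\Phi(G)\rangle.
$$
Let $\mathcal H^-\subset L^2(\gamma\otimes du)$ be spanned by the products of the $\psi'_r$ with the second chaos, and set
$$
\mathcal A^-=\{\sigma\in(\mathcal H^-)^d:\ \langle\sigma,\rho_\Phi\rangle=\ell(\Phi)/\sqrt{\log b}\ \text{ for all }\Phi\text{ in the third chaos}\}.
$$
This set is nonempty because $\Phi\mapsto\rho_\Phi$ is injective on the third chaos.

**Lemma B.2.** *The function $H$ is concave. For every $\varepsilon>0$ and all sufficiently large $b$, the following bounds hold for all $A\succ0$:*
$$
h_{\mathcal A^+}(A)\le H(A)+\varepsilon\operatorname{tr}A,\qquad
h_{\mathcal A^-}(A)\ge H(A)-\varepsilon\operatorname{tr}A.
$$

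### B.3 Coupling within a block

**Lemma B.3.** *Fix a corrector $v$, and let*
$$
x_r=m^{-1/2}\sum_{i=1}^bc_r(i)\{S(im)-S((i-1)m)\}.
$$
*For each $m\ge1$, the pair $(x,S(mb))$ can be coupled with a standard Gaussian vector $z$, independent of $S(mb)$, so that*
$$
R(u)=\sum_rP_r(u)\{\sqrt m\,(x_r-z_r)-v_r(z)\}
$$
*satisfies*
$$
\mathbb E[R(u)\mid S(mb)]=0,\qquad
\sup_u\mathbb E[|R(u)|^q\mid S(mb)]^{1/q}\le\Lambda_m+\Lambda_m^v.
$$
*Here $\Lambda_m,\Lambda_m^v\in L^q$ are functions of $S(mb)$, and $\Lambda_m$ does not depend on $v$. Moreover, $\|\Lambda_m\|_q\le C_0$ with $C_0$ independent of $m$ and $b$, and $\|\Lambda^v_m\|_q\to0$ as $m\to\infty$.*

### B.4 A moment identity with lagged weights

Let $t$ be uniform on the union of the complete level-$L$ blocks in $[0,n]$, independently of $(S,B)$. For $j\le L$, let $I_j$ be the level-$j$ block containing $t$. For $f=S$ or $B$, set
$$
Z_j(f)=\Big(b^{-j/2}\int_{I_j}\psi_r(u_j(s))\,df(s)\Big)_r.
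$$
Given $t$, the vectors $Z_j(B)$ are independent and standard Gaussian, because the test functions of coarser levels are affine on $I_j$.

Put $\eta=1/L$ and $\lambda=\lceil L^{1/4}\rceil$. With further independent standard Gaussian vectors $G_j$, let
$$
\widetilde Z_j=\sqrt{1-\eta^2}\,Z_j(B)+\eta G_j.
$$

**Lemma B.4.** *Suppose that $\mathbb E|\delta(t)|=O(\sqrt L)$, and fix $\Phi\in C_c^\infty$. Let the $w_j$ be uniformly bounded measurable functions of $I_j$ and $(\widetilde Z_i)_{j+\lambda\le i\le L}$. Then*
$$
\frac1L\sum_{j=\lambda}^L\Big|\mathbb E\big[w_j\langle\rho_\Phi(\widetilde Z_j,u_j),\delta(t)\rangle\big]-\ell(\Phi)\,\mathbb Ew_j\Big|\longrightarrow0.
$$

## C Proofs

### C.1 Proofs of the results in Sections 4 and 5

Given a partition $0=s_0<\dots<s_k=1$, *group $i$* consists of the levels $j$ with $s_i<(L-j+1)/L\le s_{i+1}$. Thus the time of the control problem runs from coarse levels to fine ones.

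**Proof of Theorem 4.1: upper bound.**

*Step 1: the control.* Fix $\varepsilon\in(0,1)$ and an admissible $M$ with $\mathbb Eg(M_1)\le V(g)+\varepsilon$. By (1), adding an independent Brownian motion of sufficiently small variance raises the cost by at most $\varepsilon$. Lemmas B.2 and B.1(i) then give $V_{\mathcal A^+}(g)\le V(g)+2\varepsilon$ for all large $b$.

Fix such a $b$. By approximation in $L^q(d\mathbb P\,ds)$, there is a control of cost at most $V(g)+3\varepsilon$ of the form
$$
\sigma_s=F_i(W_{s_1},\dots,W_{s_i}),\qquad s_i<s\le s_{i+1}.
$$
Here each $F_i$ takes finitely many values in $\mathcal A^+$ and is almost everywhere continuous.

*Step 2: the coupling.* Choose $L'$ with $b^{L'}\ge n^2$, and sample $S(b^{L'})$ and $B(b^{L'})$ independently. Then treat the levels $j=L',\dots,1$ in turn.

In each level-$j$ block, choose a corrector using only the earlier levels. Sample $(x,z)$ from the coupling of Lemma B.3 with $m=b^{j-1}$, conditionally on the increment of $S$ over the block. Different blocks are sampled conditionally independently. At the $b-1$ interior nodes, the deviations of $S$ and $B$ from their chords are defined to be $\sqrt m\sum_rP_rx_r$ and $\sqrt m\sum_rP_rz_r$.

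At each stage the increments of $S$ receive their correct conditional law, whichever corrector is used. The vectors $z$ are iid standard Gaussian and independent of $B(b^{L'})$. After inserting independent Brownian bridges between the integers, we therefore have a coupling of $S$ and $B$.

It remains to choose the correctors. Above level $L$, use any fixed one. Let $\beta$ be the column of basis functions of $\mathcal H^+$, and let $z_j(t)$ be the Gaussian vector of the level-$j$ block containing $t$. Put
$$
W^L_s(t)=L^{-1/2}\sum_{1\le L-j+1\le sL}\beta(z_j(t),u_j(t)).\tag{C.1}
$$
For a block of group $i$ with left endpoint $t'$, use the corrector corresponding to $F_i(W^L_{s_1}(t'),\dots,W^L_{s_i}(t'))$.

*Step 3: the remainders.* Let $v^{(j)}$ and $R_j$ be the corrector and the remainder of the level-$j$ block containing $t$. Uniformly in $t\le n$,
$$
\delta(t)=\sum_{j=1}^{L'}\{\sigma_{v^{(j)}}(z_j,u_j)+R_j(u_j)\}+O_{L^q}(1).
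$$
Each summand is a polygon in $u_j$ that vanishes at zero. For $j>L$, its $L^q$ norm is therefore at most $C\min(1,nb^{-j})$. These levels contribute $O(\log\log n)$ in total.

The $R_j$ are martingale differences as $j$ decreases. Only finitely many correctors occur, so Lemma B.3 gives $\|R_j\|_q\le C_0+\sum_v\|\Lambda^v_{b^{j-1}}\|_q$. By Burkholder's inequality,
$$
\limsup_n\ \sup_{t\le n}\ (\log n)^{-1/2}\Big\|\sum_{j\le L}R_j\Big\|_q\le\frac{C_1}{\sqrt{\log b}},\tag{C.2}
$$
with $C_1$ independent of $b$.

*Step 4: the main term.* Take $t$ uniform on $[0,n]$. Given $t$, the summands in (C.1) are independent and centered, with bounded moments of every order. Their covariance is a Lipschitz function of $u_j$ whose integral is $I$.

The variable $u_L$ is uniform up to $o(1)$ in total variation, and $u_{j-1}=bu_j\bmod1$. The ergodic theorem and Lyapunov's theorem thus show that the finite-dimensional laws of $W^L(t)$ converge to those of $W$.

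If $t'$ is the left endpoint of the level-$j$ block containing $t$, then $|u_{j'}(t)-u_{j'}(t')|\le b^{j-j'}$ for $j'>j$. Replacing $t'$ by $t$ therefore changes the arguments of $F_i$ by $O(L^{-1/2})$ in $L^2$. It changes the value of $F_i$ with probability $o(1)$, uniformly in $j$. By orthogonality of martingale increments, this replacement has a vanishing effect on the normalized sum. Hence
$$
(\log n)^{-1/2}\sum_{j\le L}\sigma_{v^{(j)}}(z_j,u_j)\ \Longrightarrow\ \int_0^1\sigma_s\,dW_s.
$$
The left side is bounded in every $L^r$, so its expected loss converges as well. Combining this with (1) and (C.2) gives
$$
\limsup_n\mathcal T_n(g)\le V(g)+3\varepsilon+C_2/\sqrt{\log b}.
$$
The constant $C_2$ is independent of $b$, because a bound on the expected loss bounds the $L^p$ norm. Let $b\to\infty$ and then $\varepsilon\to0$.

**Proof of Theorem 4.1: lower bound.** Consider couplings with bounded costs along a subsequence, and use the notation of Appendix B.4. The complete blocks cover a fraction $1-o(1)$ of $[0,n]$, and $g$ is bounded below. It therefore suffices to bound $\mathbb Eg(x_n)$ from below, where $x_n=\delta(t)/\sqrt{\log n}$.

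By Assumption 1(a), $\limsup\mathbb E|x_n|\le C_3$ with $C_3$ independent of $b$. In particular, Lemma B.4 applies.

*Step 1: a dual martingale.* Fix $\varepsilon>0$. For any $\varepsilon_1>0$ and large $b$, Lemma B.2 gives $\sigma\sigma^\top+\varepsilon_1I\in\mathcal C$ for all $\sigma\in\mathcal A^-$. Adding an independent Brownian motion of variance $\varepsilon_1$ thus makes $\int\sigma\,dW$ admissible. By (1), we can fix $b$ so that $V_{\mathcal A^-}(g)\ge V(g)-\varepsilon$.

Take $Y=y_0+\int\rho\,dW$ from Lemma B.1(ii). It stays in a compact subset $\mathcal D$ of the closure of $\{g^*<\infty\}$. The conjugate of $g+\varepsilon|\cdot|$ is
$$
g_\varepsilon^*(y)=\inf_{|y'|\le\varepsilon}g^*(y+y')\le g^*(y).
$$
This convex function is finite on the open $\varepsilon$-neighborhood of $\mathcal D$. It is therefore bounded and continuous on the closed $\varepsilon/2$-neighborhood, which we call $\mathcal D'$.

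Write $\rho_s=\sum_\iota\rho^\iota_s\rho_{\Phi_\iota}$, where $(\Phi_\iota)$ is a basis of the third chaos. We make two approximations, in this order.

1. Approximate each $\rho^\iota$ in $L^2(d\mathbb P\,ds)$ by a step process $F_i^\iota(W_{s_1},\dots,W_{s_i})$, with $F_i^\iota$ bounded and continuous.
2. Approximate each $\Phi_\iota$ in the Sobolev space $H^3(\gamma)$ by $\widetilde\Phi_\iota\in C_c^\infty$ with $\mathbb E\nabla\widetilde\Phi_\iota(G)=0$. This is achieved by a cutoff followed by a small correction with fixed bump functions.

*Step 2: its discrete version.* Define $W^L$ as in (C.1), now using the basis of $\mathcal H^-$ and the vectors $\widetilde Z_j$. Let
$$
\widehat Y=y_0+L^{-1/2}\sum_{j=1}^L\sum_\iota w_j^\iota\,\rho_{\widetilde\Phi_\iota}(\widetilde Z_j,u_j),
$$
with partial sums taken from $j=L$ downward and started at $y_0$. In group $i$, set $w_j^\iota=F_i^\iota(W^L_{s_1},\dots,W^L_{s_i})$, except that the weights are zero in three cases:

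- when $j<\lambda$;
- at the first $\lambda$ levels of each group;
- from $\lambda$ levels after a partial sum first lies farther than $\varepsilon/4$ from $\mathcal D$.

These weights satisfy the hypothesis of Lemma B.4. Each increment is at most $C/\sqrt L$, and $\lambda/\sqrt L\to0$. Hence $\widehat Y\in\mathcal D'$ *surely* for large $L$.

The functions involved depend on $u_j$ only through the digit $\lfloor bu_j\rfloor$, and the pairs $(\widetilde Z_j,\lfloor bu_j\rfloor)$ are iid. Without the stopping rule, Donsker's theorem shows that the partial sums converge in law, jointly with $W^L$. Their limit is as close to $Y$ as we wish, in mean-square uniform distance, if the two approximations are accurate enough.

The limiting probability of stopping can therefore be made arbitrarily small. By the Cauchy–Schwarz inequality, so can its effect on the averaged weights, since the step approximations are bounded in $L^2(d\mathbb P\,ds)$. We may thus arrange that
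$$
\liminf_n\Big\{\frac1{L\sqrt{\log b}}\sum_{j,\iota}\ell(\widetilde\Phi_\iota)\,\mathbb Ew^\iota_j-\mathbb Eg_\varepsilon^*(\widehat Y)\Big\}\ge V_{\mathcal A^-}(g)-2\varepsilon.\tag{C.3}
$$

*Step 3: conclusion.* We have $\mathbb Ex_n=0$ and $L\log b\sim\log n$. By Lemma B.4, the first term in (C.3) equals $\mathbb E\langle\widehat Y,x_n\rangle+o(1)$. Young's inequality gives
$$
g(x_n)+\varepsilon|x_n|\ge\langle\widehat Y,x_n\rangle-g^*_\varepsilon(\widehat Y).
$$
Therefore $\liminf\mathbb Eg(x_n)\ge V(g)-(3+C_3)\varepsilon$. This proves the convergence.

If $K=0$, then $M=0$ is admissible. Otherwise choose a unit vector $e$ with $K(e,e,e)\ne0$. For admissible $M$, the variance rate of $\langle e,M\rangle$ is at least $h=H(ee^\top)>0$. Lemma B.1(i), in dimension one with $\mathcal A=\{\sqrt h\}$, gives $\mathbb E|\langle e,M_1\rangle|\ge\sqrt{2h/\pi}$. This proves the last assertion. ∎

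**Proof of Corollary 4.1.** The constant rate $c_*$ is admissible. It is optimal by Lemma B.1(i) with $\mathcal A=\{\sqrt{c_*}\}$. This proves (i).

In (ii), the normalized errors are bounded in $L^p$ with $p>1$. Any subsequential limit law $\nu$ is therefore centered, and $\int g\,d\nu\le\mathbb Eg(\sqrt{c_*}G)$. Applying (i) to the losses $|x-a|$ gives
$$
D(a):=\int|x-a|\,d\nu(x)-\mathbb E|\sqrt{c_*}G-a|\ge0.
$$
On the other hand,
$$
\tfrac12\int D(a)\,g''(da)=\int g\,d\nu-\mathbb Eg(\sqrt{c_*}G)\le0.
$$
The function $D$ is continuous and the measure $g''$ has full support. Hence $D=0$, which identifies $\nu$. ∎

**Proof of Proposition 5.1.** Let $e=(\cos\theta,\sin\theta)$ and $e^\perp=(-\sin\theta,\cos\theta)$. Then
$$
K(e,e,e)=\cos(3\theta)/\sqrt2,\qquad K(e,e,e^\perp)=-\sin(3\theta)/\sqrt2.
$$
It follows that $H(ee^\top+\varepsilon I)\ge c\sqrt\varepsilon$ for small $\varepsilon$, so every member of $\mathcal C$ is positive definite. The minimum in the proposition is attained by coercivity. Let $\Gamma$ be a minimizer.

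Choose a unit vector $f$ with $K(f,f,f)=0$, so that $H(ff^\top)=0$. Remark 4.1, applied to $ff^\top+\varepsilon I$ with small $\varepsilon$, gives $\Gamma'\in\mathcal C$ with $f^\top\Gamma'f<f^\top\Gamma f$.

Put $u(s,x)=\mathbb E|x+\sqrt{1-s}\,\Gamma^{1/2}G|$. As $R\to\infty$, we have $R\,D^2u(\frac12,Rf^\perp)\to ff^\top$. Thus $\operatorname{tr}((\Gamma'-\Gamma)D^2u)<0$ on a small space-time neighborhood of $(\frac12,Rf^\perp)$ for some $R$.

Use the covariance rate $\Gamma$, except that if the process is in this neighborhood at time $1/2$, use $\Gamma'$ until it leaves. This exception has positive probability. Itô's formula then gives $\mathbb E|M_1|<u(0,0)=\mathbb E|\Gamma^{1/2}G|$, and Theorem 4.1 completes the proof. ∎

### C.2 Proofs of the results in Appendix B

**Proof of Lemma B.1.** (i) Consider the set
$$
\{\Gamma:\ \Gamma\succeq\sigma\sigma^\top\text{ for some }\sigma\in\mathcal A\}.
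$$
It is closed, convex and stable under adding positive semidefinite matrices. A point outside it is strictly separated from it by some $A\succeq0$, and hence by $A+\varepsilon I$ for small $\varepsilon$. By hypothesis, $\Gamma_s$ therefore belongs to the set.

Let $\sigma_s\in\mathcal A$ be the element of least norm with $\sigma_s\sigma_s^\top\preceq\Gamma_s$. It is bounded and progressive. By adding an arbitrarily small independent Brownian motion to $M$ and using (1), we may assume that $\Gamma_s$ is uniformly positive definite. With another independent Brownian motion $W'$, define
$$
dW=\sigma^\top\Gamma^{-1}dM+(I-\sigma^\top\Gamma^{-1}\sigma)^{1/2}dW'.
$$
By Lévy's theorem $W$ is a Brownian motion, and $d\langle M,W\rangle=\sigma\,ds$. Testing against stochastic integrals of $W$ shows that
$$
\mathbb E[M_1\mid W]=\int_0^1\mathbb E[\sigma_s\mid\mathcal F_s^W]\,dW_s.
$$
The integrand lies in $\mathcal A$ because $\mathcal A$ is affine. Jensen's inequality proves (i).

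(ii) The functional $\xi\mapsto\mathbb Eg(\xi)$ is convex and continuous on $L^q$. The terminal values in the definition of $V_{\mathcal A}$ form an affine subspace of $L^q$. Let $\xi_0$ be one of them, and let $q'$ be conjugate to $q$. Fenchel–Rockafellar duality gives $Y_1\in L^{q'}$, orthogonal to the directions of this subspace, with
$$
V_{\mathcal A}(g)=\mathbb E\langle Y_1,\xi_0\rangle-\mathbb Eg^*(Y_1).
$$
Write $Y_1=y_0+\int_0^1\rho\,dW$ by martingale representation. Orthogonality forces $\rho_s\in\mathcal R$, and then $\mathbb E\langle Y_1,\xi_0\rangle=\mathbb E\int_0^1a(\rho_s)ds$.

Finally, stop $Y$ when $|Y|$ reaches a large level. By Jensen's inequality, this does not increase $\mathbb Eg^*(Y_1)$. By dominated convergence, it changes the other term arbitrarily little. ∎

**Proof of Lemma B.2.**

*Step 1: diagonalization.* Put $\omega_r^+=4b\sin^2(\pi r/2b)$ and $\omega_r^-=\int(\psi_r')^2$, and define
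$$
\chi_b^\pm(\alpha_1,\alpha_2,\alpha_3)=\frac16\sum_{j,k,l}\frac{(\tau^\pm_{jkl})^2}{\omega_j^\pm/\alpha_1+\omega_k^\pm/\alpha_2+\omega_l^\pm/\alpha_3}.
$$
Let $H_b^\pm$ be defined like $H$, with $\chi_b^\pm$ in place of $\chi$. Work in an eigenbasis of $A$. For an index $\mu=(r,i)$, write $m_\mu=\omega_r^\pm/\alpha_i$.

We have $P_r(i/b)=\sqrt{2/b}\,\sin(\pi ri/b)/(2\sin(\pi r/2b))$. Convexity between the nodes and orthogonality of the sines give
$$
\langle\sigma_v,A\sigma_v\rangle\le\sum_\mu\mathbb Ev_\mu(G)^2/m_\mu.
$$
Write $v_\mu=\frac12\sum_{\nu,\xi}a_{\mu;\nu\xi}(\mathrm{He}_2)_{\nu\xi}$, with $a$ symmetric in $\nu,\xi$. The corrector condition becomes
$$
a_{\mu;\nu\xi}+a_{\nu;\xi\mu}+a_{\xi;\mu\nu}=T^+_{\mu\nu\xi}.
$$
The preceding upper bound equals $\frac12\sum a_{\mu;\nu\xi}^2/m_\mu$. By the Cauchy–Schwarz inequality, it is minimized by
$$
a_{\mu;\nu\xi}=\frac{m_\mu T^+_{\mu\nu\xi}}{m_\mu+m_\nu+m_\xi},
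$$
and its minimum is $H_b^+(A)$. Thus $h_{\mathcal A^+}\le H_b^+/\log b$. Also, $H_b^+$ is concave, being a minimum of linear functions of $A$.

For $\sigma\in\mathcal A^-$ and $\Phi$ in the third chaos, completing the square gives
$$
(\log b)\langle\sigma,A\sigma\rangle\ge2\ell(\Phi)-\langle\rho_\Phi,A^{-1}\rho_\Phi\rangle.
$$
Take $\Phi=\frac16\langle a,\mathrm{He}_3\rangle$ with $a_{\mu\nu\xi}=T^-_{\mu\nu\xi}/(m_\mu+m_\nu+m_\xi)$. The right side is then $H_b^-(A)$, so $h_{\mathcal A^-}\ge H_b^-/\log b$.

It now suffices to show, for fixed positive $\alpha_1,\alpha_2,\alpha_3$, that
$$
\chi_b^+/\log b\to\chi,\qquad\liminf_b\chi_b^-/\log b\ge\chi.\tag{C.4}
$$
Indeed, these functions are nonnegative, homogeneous and nondecreasing in each argument. The function $\chi$ is continuous on $[0,1]^3$ and vanishes when an argument vanishes. Comparison with a finite grid therefore makes the required one-sided bounds uniform. Concavity of $H$ follows from that of $H_b^+$.

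*Step 2: the upper model.* Let $Q=j^2/\alpha_1+k^2/\alpha_2+l^2/\alpha_3$. Consider the positive triples below $b$ in which one index is the sum of the other two. Up to a common sign, these correspond to the points with nonzero coordinates in the lattice $\{\theta\in\mathbb Z^3:\theta_1+\theta_2+\theta_3=0\}$.

As a form in $(\theta_1,\theta_2)$, $Q$ has determinant $(\alpha_1+\alpha_2+\alpha_3)/(\alpha_1\alpha_2\alpha_3)$. Comparison with an integral therefore gives, for the sum over these triples,
$$
\sum\frac1Q=\pi\sqrt{\frac{\alpha_1\alpha_2\alpha_3}{\alpha_1+\alpha_2+\alpha_3}}\,\log b+O(1)=12\pi^2\chi\log b+O(1).\tag{C.5}
$$
The product formula for cosines shows that $\tau^+_{jkl}=(2b)^{-1/2}$ on these triples. It equals $-(2b)^{-1/2}$ when $j+k+l=2b$, and it vanishes otherwise.

The triples with $j+k+l=2b$ contribute $O(1)$ to $\chi_b^+$. Replacing $\omega_r^+$ by $\pi^2r^2/b$ changes each of the other $O(b^2)$ terms by $O(b^{-2})$. Hence $\chi_b^+=\chi\log b+O(1)$.

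*Step 3: the lower model.* Expanding in the basis $(\psi_r)$ shows that
$$
\chi_b^-=\frac16\max_{f\in\Psi^{\otimes3}}\Big\{2\int_0^1f(u,u,u)\,du-\sum_{i=1}^3\frac1{\alpha_i}\int_{[0,1]^3}|\partial_if|^2\Big\}.\tag{C.6}
$$
Let $s_j$ be the polygon interpolating $\sqrt2\sin(\pi ju)$ at the nodes. The $s_j$ are orthogonal, as are their derivatives, with $\|s_j\|_2\le1$ and $\|s_j'\|_2\le\pi j$.

By summation by parts, the integrals of $s_j$ against $1$ and $u$ are $O(1/j)$, uniformly in $b$. Subtracting $O(1/j)$ multiples of $s_1$ and $s_2$ thus produces $\tilde s_j\in\Psi$. On the indices $j\ge J$, the Gram matrices of $(\tilde s_j)$ and $(\tilde s_j')$ are at most $1+O(J^{-1/2})$ times $I$ and $\operatorname{diag}(\pi^2j^2)$, respectively.

Fix $R$, then $J\ge2R$ and a small $\vartheta>0$. Consider the triples in $[J,\vartheta b]^3$ for which one of $j+k-l$, $j+l-k$, $k+l-j$ equals an odd integer $r$ with $|r|\le R$. For these, the product formula for sines gives
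$$
\int_0^1\tilde s_j\tilde s_k\tilde s_l=\frac{\sqrt2}{\pi r}+O(J^{-1}+\vartheta^2).
$$
In (C.6), take
$$
f=\sum\frac{\sqrt2}{\pi r}\,\frac{1}{\pi^2Q}\ \tilde s_j\otimes\tilde s_k\otimes\tilde s_l,
$$
summed over these triples. For each fixed $r$, the sum of $1/Q$ still obeys (C.5). Let $b\to\infty$, and then $J\to\infty$ and $\vartheta\to0$. We obtain
$$
\liminf_b\frac{\chi_b^-}{\log b}\ge2\chi\sum_{|r|\le R,\ r\text{ odd}}\frac2{\pi^2r^2}.
$$
The last sum tends to $1/2$ as $R\to\infty$. This proves (C.4). ∎

**Proof of Lemma B.3.**

*Step 1: conditioning and smoothing.* Arrange the steps in $m$ columns $(X_{(i-1)m+l})_{1\le i\le b}$. Let $\mathcal G$ be generated by the unordered columns. Then $S(mb)$ is $\mathcal G$-measurable, and given $\mathcal G$ the columns are ordered uniformly and independently.

Write $x=m^{-1/2}\sum_l\zeta_l$, where $\zeta_l=(\sum_ic_r(i)X_{(i-1)m+l})_r$. Given $\mathcal G$, the $\zeta_l$ are independent and centered. Their covariances are $I_{b-1}\otimes\Sigma_l$, where $\Sigma_l$ is the sample covariance of column $l$ with divisor $b-1$. The norm $|\zeta_l|^2=(b-1)\operatorname{tr}\Sigma_l$ is $\mathcal G$-measurable.

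Put $\widehat\Sigma=m^{-1}\sum_l\Sigma_l$. Applying the Marcinkiewicz–Zygmund inequality within and then across columns gives
$$
\|\widehat\Sigma-I\|_q\le C(mb)^{-1/2},\tag{C.7}
$$
with $C$ independent of $b$.

For an independent copy $X'$ of $X$, choose $R_0$ so that
$$
\mathbb E[(X-X')(X-X')^\top1\{|X-X'|\le R_0\}]\succeq I.
$$
Let $J_l$ be the average of the same matrix expression over the pairs of distinct positions in column $l$.

Let $U_1,\dots,U_{b-1}$ be iid symmetric vectors, independent of the walk, with a smooth characteristic function supported in the ball of radius $1/R_0$. Such a characteristic function is obtained by normalizing the self-convolution of an even bump function. The law of $U_i$ has all moments and does not depend on $b$. With $U_0=U_b=0$, put
$$
\tilde x_r=x_r+m^{-1/2}\sum_ic_r(i)(U_i-U_{i-1}).
$$

Given $\mathcal G$, couple $\tilde x$ with $z\sim\gamma$ so as to minimize the conditional $L^q$ norm $e_m$ of
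$$
E=\sqrt m\,(\tilde x-\widehat\Sigma^{1/2}z)-v(z).
$$
Here matrices act on each $\mathbb R^d$ component. The coupling can be chosen measurably (Villani, 2009, Corollary 5.22) and extended to $x$ by gluing. The vector $z$ is independent of $\mathcal G$, and $\mathbb E[R(u)\mid\mathcal G]=0$.

If $U(u)$ denotes the polygon through the $U_i$, then
$$
R(u)=\sum_rP_r(u)E_r+\sqrt m\,(\widehat\Sigma^{1/2}-I)\sum_rP_r(u)z_r-U(u).
$$
Since $\sum_rP_r(u)^2\le b/4$, the last two terms have conditional $L^q$ norm at most $C(1+\sqrt{mb}\,|\widehat\Sigma-I|)$, with $C$ independent of $b$ and $v$. In view of (C.7), the conditional $L^q$ norm of this bound given $S(mb)$ serves as $\Lambda_m$. It remains to prove that $\mathbb Ee_m^q\to0$.

*Step 2: a density expansion.* Put $\epsilon^4=m^{-2}\sum_l|\zeta_l|^4$. For a small constant $\epsilon_0$, let $\Omega_m$ be the event
$$
|\widehat\Sigma-I|\le\tfrac12,\qquad m^{-1}\sum_lJ_l\succeq\tfrac12I,\qquad\epsilon\le\epsilon_0.
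$$
Its probability tends to one, and on it $\epsilon^4\ge c/m$. Work conditionally on $\mathcal G$ in this event. Set
$$
y=\widehat\Sigma^{-1/2}\tilde x,\qquad \xi_l=m^{-1/2}\widehat\Sigma^{-1/2}\zeta_l,\qquad T=\sum_l\mathbb E[\xi_l^{\otimes3}\mid\mathcal G].
$$
By the Cauchy–Schwarz inequality, $|T|\le C\epsilon^2$. We claim that, for each fixed $k$, the density of $y$ is
$$
\varphi\big(1+\tfrac16\langle T,\mathrm{He}_3\rangle+\Pi\big)+\Delta,\qquad|\Delta(z)|\le C\epsilon^k(1+|z|)^{-k},\tag{C.8}
$$
where $\Pi$ is a polynomial of bounded degree with coefficients $O(\epsilon^4)$.

Let $\phi_l$ be the conditional characteristic function of $\xi_l$. For complex $s$ with $|s|\le2\epsilon^{-1/2}$, Taylor expansion gives
$$
\sum_l\log\phi_l(s)=-\tfrac12\,s\cdot s+\tfrac16\langle T,(\mathrm is)^{\otimes3}\rangle+\sum_{j=4}^kp_j(s)+O((\epsilon|s|)^{k+1}).
$$
Here $p_j$ is homogeneous of degree $j$ with coefficients $O(\epsilon^j)$. All terms after the first are bounded on this region. We may therefore exponentiate and expand, and Cauchy's estimates control the derivatives of the remainder at real points with $|s|\le\epsilon^{-1/2}$.

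The smoothing factor also has a Taylor expansion of any order, whose nonconstant coefficients are $O(1/m)=O(\epsilon^4)$. Hence, on this real region, the characteristic function of $y$ agrees with the transform of the first term in (C.8), for a suitable $\Pi$, up to $C\epsilon^ke^{-|s|^2/4}$. The same bound holds for derivatives of order at most $k$.

For larger real $s$, put $\theta_i=m^{-1/2}\sum_rc_r(i)\widehat\Sigma^{-1/2}s_r$. The smoothing factor vanishes unless $|\theta_i-\theta_{i+1}|\le1/R_0$ for all $i$. Since $\sum_i\theta_i=0$, some difference $w=\theta_i-\theta_{i+1}$ satisfies $|w|\ge c|s|/\sqrt m$.

Average over the exchange of positions $i$ and $i+1$, and use $|\cos(a/2)|\le1-a^2/10$ for $|a|\le1$. On the support of the smoothing factor, this gives
$$
|\phi_l(s)|\le1-w^\top J_lw/10.
$$
The product of the $|\phi_l|$, with any $k$ factors omitted, is thus at most $Ce^{-c|s|^2}$. Moreover, $\sum_l|D\phi_l|\le C|s|$, and $\sum_l|D^j\phi_l|\le C$ for $j\ge2$. By Leibniz's rule, the derivatives of the characteristic function of $y$ up to order $k$ are at most $C(1+|s|)^ke^{-c|s|^2}$.

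The difference between the two transforms, and its derivatives up to order $k$, therefore have $L^1$ norm $O(\epsilon^k)$. Fourier inversion proves (C.8).

*Step 3: convergence in probability.* Fix $k$ so large that $\Delta$ contributes $O(\epsilon^4)$ in Lemma A.1. By the law of large numbers, $\widehat\Sigma\to I$, $m\epsilon^4\to\mathbb E|\zeta_1|^4$ and $\sqrt m\,T\to T^+$ in probability.

Given $a>0$, choose $\tilde v\in C_c^\infty$ with
$$
\|v-\tilde v\|_{L^q(\gamma)}+\|\partial^*(v-\tilde v)\|_{L^q(\gamma)}\le a.
$$
For large $m$, the map $\Theta=\mathrm{id}+m^{-1/2}\tilde v$ is a $2$-Lipschitz diffeomorphism. It satisfies
$$
\varphi(\Theta)\det D\Theta=\varphi\,\big(1-m^{-1/2}\partial^*\tilde v+O(1/m)\big).
$$
By (C.8) and the corrector condition, the density of $\Theta^{-1}(y)$ has the form required in Lemma A.1, with
$$
f=m^{-1/2}\partial^*(v-\tilde v)+o_{\mathbb P}(m^{-1/2})\quad\text{in }L^q(\gamma).
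$$
Apply that lemma and then the map $\Theta$. This yields a coupling in which $\sqrt m(y-z)-v(z)$ has conditional $L^q$ norm at most $Ca+o_{\mathbb P}(1)$. Since $a$ is arbitrary and $\widehat\Sigma\to I$, we conclude that $e_m\to0$ in probability.

*Step 4: uniform integrability.* On $\Omega_m$, applying Lemma A.1 directly to (C.8) gives $e_m\le C(1+\sqrt m\,\epsilon^2)$. Off $\Omega_m$, an independent coupling gives $e_m\le C\sqrt m(1+|\widehat\Sigma|)^{1/2}$. In all cases, therefore,
$$
e_m\le C\Big(1+\sqrt m\,|\widehat\Sigma-I|+\sqrt m\,\epsilon^2+\sqrt m\,1\big\{m^{-1}\textstyle\sum_lJ_l\not\succeq I/2\big\}\Big).
$$
The $q$th powers of the three random terms are uniformly integrable. The first is the norm of a normalized centered iid sum with finite $q$th moment. The second is the square root of an iid average with finite moment of order $q/2$. The event in the third has exponentially small probability, because the $J_l$ are bounded. Hence $\mathbb Ee_m^q\to0$. ∎

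**Proof of Lemma B.4.** Fix $j$, put $N=b^j$, and first condition on $I_j$. Let $\bar w$ and $\bar\Phi$ be $w_j$ and $\Phi$ averaged over the added Gaussian noise. For example,
$$
\bar\Phi(z)=\mathbb E\Phi(\sqrt{1-\eta^2}\,z+\eta G).
$$
The derivatives of $\bar\Phi$ of each fixed order are bounded uniformly in $\eta$. Differentiating the Gaussian density shows that derivatives of $\bar w$ of order $r\le4$, in unit directions, are at most $C\eta^{-r}$. This bound does not depend on the number of arguments. Define
$$
F(f)=\bar w\big((Z_i(f))_{j+\lambda\le i\le L}\big)\,\bar\Phi(Z_j(f)).
$$

*Step 1: comparison of the two laws.* Regard $F$ as a function of the steps of a polygonal path. If step $k$ lies in $I_j$, each derivative in that step falling on $\bar\Phi$ contributes a factor $O(N^{-1/2})$. Otherwise such derivatives vanish.

Each derivative falling on $\bar w$ contributes a factor $O(\eta^{-1}b^{-i/2})$, where $i\ge j+\lambda$ is the lowest level whose block $I_i$ contains the step. It vanishes if there is no such level. At most $b^i$ steps have a given value of $i$, and $b^{-\lambda/2}$ is smaller than every negative power of $L$.

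Summed over all steps, the third- and fourth-order terms in which $\bar w$ is differentiated are therefore $o(N^{-1/2})$. The other fourth-order terms sum to $O(1/N)$. Lindeberg's replacement argument gives
$$
\mathbb EF(S)-\mathbb EF(B)=\frac16\sum_{k\text{ in }I_j}\big\langle K,\mathbb E[\bar w\,\partial_k^3\bar\Phi]\big\rangle+o(N^{-1/2}).
$$
The expectations on the right are taken under the hybrid laws, with step $k$ set to zero. We have also replaced the interpolation of $B$ by $B$ itself. This is harmless, since it changes $Z_i$ by $O(b^{-i})$ in $L^2$.

A second replacement argument, now with third-order remainders, changes $\mathbb E[\bar wD^3\bar\Phi]$ to its value under $B$ with error $O(N^{-1/2})$. Under $B$ the two factors are independent. Summing the resulting Riemann sums over $k$, and using $N\ge b^\lambda\to\infty$, we obtain
$$
\sqrt N\,\{\mathbb EF(S)-\mathbb EF(B)\}=\ell(\Phi)\,\mathbb Ew_j+o(1).\tag{C.9}
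$$
This holds uniformly in $j$ and $I_j$. From now on we also average over $I_j$.

*Step 2: expansion along the coupling.* Integration by parts gives
$$
\xi_j:=Z_j(S)-Z_j(B)=-N^{-1/2}\Big(\frac1N\int_{I_j}\psi_r'(u_j(s))\,\delta(s)\,ds\Big)_r.
$$
Thus $\mathbb E|\xi_i|\le C\sqrt L\,b^{-i/2}$ for every $i\le L$. Consequently,
$$
\sqrt N\,\mathbb E|\bar w(S)-\bar w(B)|\le CL^{3/2}b^{-\lambda/2}=o(1).
$$
By Taylor's formula for $\bar\Phi$, the left side of (C.9) equals
$$
\sqrt{1-\eta^2}\ \mathbb E\big[w_j\langle\rho_\Phi(\widetilde Z_j,u_j),\delta(t)\rangle\big]+O(\mathbb Er_j)+o(1),
$$
where $r_j=\sqrt N\min(|\xi_j|,|\xi_j|^2)$. It remains to show that $\sum_j\mathbb Er_j=o(L)$, using only the first-moment bound on $\delta$.

*Step 3: the remainder.* Let $O_j$ be the oscillation of $\delta$ on $I_j$. Since $\int\psi_r'=0$, we have $r_j\le CO_j$. We distinguish three cases.

(a) Suppose that $O_j>L\sqrt N$. By (A.1), this event contributes at most
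$$
C(N^{-1/2}L^{-3}+L\sqrt Ne^{-cL^2})
$$
to $\mathbb Er_j$. This is $o(1)$ uniformly for $N\le b^L$.

(b) Suppose that $O_j\le L\sqrt N$ and $\sup_{I_j}|\delta|>2L^3\sqrt N$. Then $|\delta|\ge L^3\sqrt N$ throughout the block, so $r_j\le CL^{-2}|\delta(t)|$. The contribution is $O(L^{-3/2})$.

(c) Suppose that $\sup_{I_j}|\delta|\le2L^3\sqrt N$. Split $\delta$ according to whether $|\delta|\le\sqrt N/L$, and split $\xi_j=\xi'+\xi''$ correspondingly. We have $\min(|\xi_j|,|\xi_j|^2)\le4|\xi'|^2+2|\xi''|$. The contribution is therefore at most
$$
\frac CL\,\mathbb E|\delta(t)|+C\,\mathbb E\Big[|\delta(t)|\,1\big\{b^{j/2}/L<|\delta(t)|\le2L^3b^{j/2}\big\}\Big].
$$
Any given value of $|\delta(t)|$ belongs to only $O(\log L)$ of these windows. The sum over $j$ is thus $O(\sqrt L\log L)$.

The three cases together give $\sum_j\mathbb Er_j=o(L)$, as required. ∎
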